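\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\vp}{\varphi}

\title{Wegner's conjecture for planar graphs with large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An {\it $r$-hued coloring} of a graph is a proper coloring in which every vertex $v$ sees at least $\min\{r,d(v)\}$ colors on its neighbors.
When $r$ is the maximum degree $\Delta$, this is a proper coloring of the square of the graph.
Wegner conjectured in 1977 that the square of a planar graph with $\Delta\ge 8$ can be colored with $\lfloor 3\Delta/2\rfloor+1$ colors, and Havet, van den Heuvel, McDiarmid, and Reed showed that $(3/2+o(1))\Delta$ colors are enough.

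We prove Wegner's conjecture for all sufficiently large $\Delta$.
More generally, for fixed $t$ and sufficiently large $r$, we show that every graph with no $K_{3,t}$-minor has an $r$-hued coloring with $\lfloor 3r/2\rfloor+1$ colors.
The bound is sharp, it holds on every fixed surface, and it confirms a conjecture of Song, Fan, Chen, Sun, and Lai for large $r$.
\end{abstract}

\section{Introduction and notation}

We consider finite graphs without loops, and parallel edges are allowed only when we use the word {\it multigraph}.
The {\it square} $G^2$ of a graph $G$ has vertex set $V(G)$, and two vertices are adjacent in $G^2$ when their distance in $G$ is $1$ or $2$.
For a graph with maximum degree $\Delta$, the chromatic number $\chi(G^2)$ can be quadratic in $\Delta$, but for planar graphs it is linear.
The central problem in this area is the following conjecture; see~\cite{Cranston} for a survey.

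\begin{conjecture}[\cite{Wegner}]\label{conj:wegner}
If $G$ is a planar graph with maximum degree $\Delta$, then $\chi(G^2)$ is at most $7$ when $\Delta=3$, at most $\Delta+5$ when $4\le\Delta\le7$, and at most $\lfloor 3\Delta/2\rfloor+1$ when $\Delta\ge8$.
\end{conjecture}

The case $\Delta=3$ was proved by Thomassen~\cite{Thomassen} and by Hartke, Jahanbekam, and Thomas~\cite{HJT}, and to our knowledge no other value of $\Delta$ has been settled.
General upper bounds include $2\Delta+25$ by van den Heuvel and McGuinness~\cite{HM}, $9\Delta/5+O(1)$ by Agnarsson and Halld\'orsson~\cite{AH}, and $\lceil 5\Delta/3\rceil+78$ by Molloy and Salavatipour~\cite{MS}.
Lih, Wang, and Zhu~\cite{LWZ} obtained the bound $\lfloor 3\Delta/2\rfloor+1$ for graphs with no $K_4$-minor and $\Delta\ge4$.
For large $\Delta$, the strongest result that we know of is due to Havet, van den Heuvel, McDiarmid, and Reed, who proved it for list coloring as well:

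\begin{theorem}[\cite{HHMR}]\label{thm:HHMR}
For fixed $t$, if $G$ is a graph with no $K_{3,t}$-minor and with maximum degree $\Delta$, then $\chi(G^2)\le(3/2+o(1))\Delta$.
\end{theorem}

An {\it $r$-hued} (or {\it $r$-dynamic}) {\it $k$-coloring} of a graph is a proper $k$-coloring in which at least $\min\{r,d(v)\}$ distinct colors appear on the neighbors of each vertex $v$.
Let $\chi_r(G)$ be the least $k$ for which $G$ has such a coloring, so $\chi_r(G)=\chi(G^2)$ when $r\ge\Delta$.
Song, Fan, Chen, Sun, and Lai proposed an extension of Conjecture~\ref{conj:wegner} with no restriction on the degrees.
For $r\ge8$ it reads as follows.

\begin{conjecture}[\cite{SFCSL}]\label{conj:song}
For $r\ge8$, if $G$ is a planar graph, then $\chi_r(G)\le\lfloor 3r/2\rfloor+1$.
\end{conjecture}

Song and Lai~\cite{SL} proved the bound $2r+16$.
Amini, Esperet, and van den Heuvel~\cite{AEH} proved a theorem on so-called $\Sigma$-colorings that gives $(3/2+o(1))r$ on every fixed surface.
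They also showed that the clique number of the square is at most $3\Delta/2+O(1)$ on such a surface.

We remove the error term in the bound of Theorem~\ref{thm:HHMR}, and we do so for $r$-hued coloring:

\begin{theorem}\label{thm:main}
For every $t\ge3$, there is an $r_0$ such that if $r\ge r_0$ and $G$ is a graph with no $K_{3,t}$-minor, then $\chi_r(G)\le\lfloor 3r/2\rfloor+1$.
\end{theorem}

By Euler's formula, a graph of Euler genus at most $g$ has no $K_{3,2g+3}$-minor.
Theorem~\ref{thm:main} therefore applies to every fixed surface.
With $t=3$ it proves Conjecture~\ref{conj:song} for large $r$, and with $r=\Delta$ it gives the following.

\begin{corollary}\label{cor:wegner}
There is a $\Delta_0$ such that if $G$ is a planar graph with maximum degree $\Delta\ge\Delta_0$, then $\chi(G^2)\le\lfloor 3\Delta/2\rfloor+1$.
\end{corollary}

Both statements are sharp by Wegner's example.
Take vertices $a,b,c$ and the edge $ab$.
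Join $c$ to each of $a$ and $b$ by $\lfloor r/2\rfloor$ paths of length two, and join $a$ to $b$ by $\lceil r/2\rceil-1$ such paths.
This planar graph has maximum degree $r$, and its $\lfloor 3r/2\rfloor+1$ vertices other than $c$ form a clique in the square.

Our plan has a parallel in the work of Cho, Choi, Kwon, and Park~\cite{CCKP} on proper conflict-free coloring, another relaxation of coloring the square.
They postpone vertices that have few forbidden colors, and use discharging to isolate the extremal structure, a subdivided graph.
They then regard the $2$-vertices as the edges of an auxiliary graph, apply a classical coloring theorem to that whole graph, and color the $2$-vertices last.
Here the extremal structure is a subdivided triangle with multiple edges, and the classical theorem concerns edge-coloring.

Edge-colorings of an auxiliary multigraph were already used for squares in~\cite{HHMR,AEH}.
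Those proofs extend a coloring of the rest of the graph by a probabilistic argument built on a theorem of Kahn~\cite{Kahn}.
We instead color one multigraph for the entire graph in advance, and repair the few conflicts with spare colors.
The multigraph is defined from a vertex ordering with bounded weak coloring number.
Orderings of this kind were applied to proper conflict-free coloring in~\cite{Hickingbotham} and to $r$-hued coloring in~\cite{GU}.

Section~\ref{sec:bundles} constructs the multigraph and records its properties.
Section~\ref{sec:reducible} lists three reducible configurations and shows how to color them.
Section~\ref{sec:discharging} shows by discharging that one of them is always present, which completes the proof of Theorem~\ref{thm:main}.

Some notation remains to be fixed.
We write $d(v)$ for the degree of $v$, and $H[U]$ for the subgraph of $H$ induced by $U$.
Given a linear order $<$ on $V(G)$, we say that $u$ is {\it earlier} than $v$, and $v$ is {\it later} than $u$, if $u<v$.
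Let $W(v)$ be the set of vertices $u$ for which some path of length at most $5$ from $v$ to $u$ has $u$ as its earliest vertex.
Thus $W(v)$ contains $v$ and all earlier neighbors of $v$.

\section{Graphs with no $K_{3,t}$-minor: Bundles}\label{sec:bundles}

Besides Hall's theorem, we use two known results.
The first is the bound on the weak $5$-coloring number due to van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich, and Siebertz.
The second is due to Nishizeki and Kashiwagi.

\begin{theorem}[\cite{HOQRS}]\label{thm:wcol}
For $s\ge4$, if $G$ has no $K_s$-minor, then $V(G)$ has a linear order in which $|W(v)|\le 11(s-3)\binom{s+3}{5}$ for every vertex $v$.
\end{theorem}

\begin{theorem}[\cite{NK}]\label{thm:NK}
A multigraph $M$ with maximum degree at most $r$ has a proper edge-coloring with $\max\{\lfloor 1.1r+0.8\rfloor,\lceil\Gamma\rceil\}$ colors, where $\Gamma$ is the maximum of $|E(M[S])|/\lfloor |S|/2\rfloor$ over all $S\subseteq V(M)$ with $|S|\ge3$.
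\end{theorem}

Fix $t\ge3$, and define the constants
\[
\kappa=11t\binom{t+6}{5},\qquad \alpha=4t\kappa^2,\qquad \beta=2t\kappa^3,\qquad D=1000\alpha\beta,\qquad \eta=\frac{1}{10^4\alpha\kappa}.
\]
From now on, $r$ is sufficiently large compared with these constants, and
\[
k=\lfloor 3r/2\rfloor+1,\qquad n=\lceil r/5\rceil .
\]
Let $G$ be a graph with no $K_{3,t}$-minor.
Then $G$ has no $K_{t+3}$-minor, so by Theorem~\ref{thm:wcol} we may fix an order on $V(G)$ with $|W(v)|\le\kappa$ for every $v$.

For a vertex $x$, let $\Sigma(x)$ consist of the $\min\{r,d(x)\}$ earliest neighbors of $x$, and let $\Sigma[x]=\Sigma(x)\cup\{x\}$.
Let $G^*$ be obtained from $G$ by making each $\Sigma(x)$ a clique.
A proper coloring of $G^*$ is an $r$-hued coloring of $G$, so our goal is to color $G^*$ with $k$ colors.

If $v\in\Sigma(x)$ and $x<v$, then $x$ is a {\it parent} of $v$ and $v$ is a {\it child} of $x$.
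The parents of $v$ lie in $W(v)$, and we list them from earliest to latest.
For distinct vertices $a$ and $b$, the {\it bundle} $B_{ab}=B_{ba}$ is the set of vertices whose first two parents are $a$ and $b$.
Its {\it ends} are $a$ and $b$, and the later end is its {\it owner}.
Distinct bundles are disjoint, and $B_{ab}\subseteq\Sigma(a)\cap\Sigma(b)$.

If $a<b$ and $B_{ab}\ne\emptyset$, then $a\in W(b)$.
Hence a vertex $x$ owns at most $\kappa$ non-empty bundles.
We can therefore choose $\theta(x)\in\{\eta,\eta^2,\ldots,\eta^{\kappa+1}\}$ so that no bundle owned by $x$ has its size in the interval $[\eta\theta(x)r,\ \theta(x)r)$.
A bundle owned by $x$ is {\it heavy} if its size is at least $\theta(x)r$, and {\it light} otherwise.
A vertex is {\it heavy} if it lies in a heavy bundle.
We partition $\Sigma(x)$ into three sets:
\begin{itemize}
\item the {\it major children} of $x$, which are the vertices whose first parent is $x$ together with the heavy vertices whose second parent is $x$;
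\item the union $\Lambda(x)$ of the light bundles owned by $x$;
\item the set $O(x)$ of all other vertices in $\Sigma(x)$.
\end{itemize}
A heavy vertex is a major child of exactly the two ends of its bundle.
Any other vertex is a major child only of its first parent, if it has one.

\begin{lemma}\label{lem:basic}
For every vertex $x$, the following hold:
\begin{enumerate}[(i)]
\item $|\Lambda(x)|\le\kappa\eta r$, and $|\Lambda(x)|\le\kappa\eta|B|$ for every heavy bundle $B$ owned by $x$.
\item At most $\eta^{-\kappa-1}$ heavy bundles have $x$ as an end.
\item $|O(x)|\le t\kappa^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the choice of $\theta(x)$, a light bundle owned by $x$ has fewer than $\eta\theta(x)r$ vertices.
Thus $|\Lambda(x)|\le\kappa\eta\theta(x)r$, which gives both inequalities.

(ii) These bundles are disjoint subsets of $\Sigma(x)$, each of size at least $\eta^{\kappa+1}r$.

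(iii) At most $\kappa$ vertices of $O(x)$ are earlier than $x$.
Every other $v\in O(x)$ is a child of $x$ whose first two parents are earlier than $x$, so these two parents lie in $W(x)$.
A fixed pair in $W(x)$ arises from at most $t-1$ such vertices $v$, since $G$ does not contain $K_{3,t}$.
Hence $|O(x)|\le\kappa+(t-1)\kappa^2\le t\kappa^2$.
\end{proof}

Let $M$ be the multigraph on $V(G)$ that has one edge for each heavy vertex, joining the ends of its bundle.
The maximum degree of $M$ is at most $r$.
A set $T=\{a,b,c\}$ of three vertices is a {\it tight triple} if $M[T]$ has at least $7r/5$ edges.
In that case $a,b,c$ are the {\it hubs} of $T$, and $B_{ab},B_{bc},B_{ca}$ are the {\it bundles of $T$}.

\begin{lemma}\label{lem:triple}
The following hold:
\begin{enumerate}[(i)]
\item Each bundle of a tight triple is heavy and has at least $2r/5$ vertices.
\item Distinct tight triples are disjoint.
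\item If two hubs $a$ and $b$ of a tight triple are adjacent in $G$, then $a\in\Sigma(b)$ and $b\in\Sigma(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At most $r$ edges of $M[\{a,b,c\}]$ are incident with $c$, so at least $2r/5$ of them join $a$ and $b$.

(ii) By (i), a vertex in two tight triples would be an end of three bundles of size at least $2r/5$.
Its degree in $M$ would then exceed $r$.

(iii) The set $\Sigma(a)$ contains a vertex of $B_{ab}$, and this vertex is later than $b$.
Since $\Sigma(a)$ consists of the earliest neighbors of $a$, it contains $b$.
The same argument gives $a\in\Sigma(b)$.
\end{proof}

We now define two graphs $L$ and $J$ on $V(G)$.
The graph $L$ joins, for every $x$, each vertex of $\Lambda(x)$ to all other vertices of $\Sigma(x)\setminus O(x)$.
The graph $J$ has the following edges:
\begin{itemize}
\item the edges of $G$;
\item for every $x$, the edges joining a vertex of $O(x)$ to another vertex of $\Sigma(x)$;
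\item for every tight triple $T$ and all distinct $a,b\in T$, the edges joining $a$ to the vertices of $\Sigma[b]\setminus\{a\}$.
\end{itemize}
Edges of the last kind are the {\it guard edges} of $T$.
They need not belong to $G^*$, and they will save one color when $r$ is odd.
Observe that every edge of $G^*$ belongs to $J$, belongs to $L$, or joins two major children of a common parent.

\begin{lemma}\label{lem:sparse}
For every $U\subseteq V(G)$, we have $|E(J[U])|\le\beta|U|$ and $|E(L[U])|\le2\kappa\eta r|U|$.
\end{lemma}

\begin{proof}
It suffices to orient $J$ and $L$ with maximum out-degree at most $\beta$ and $2\kappa\eta r$, respectively.
Direct an edge of $L$ arising from $x$ from $v\in\Sigma(x)\setminus O(x)$ to $w\in\Lambda(x)$.
Since $x$ is one of the first two parents of $v$, the bound follows from Lemma~\ref{lem:basic}~(i).

Now consider $J$.
If an edge belongs to $G$, or joins two vertices of $\Sigma(x)$ that are both earlier than $x$, then direct it from its later end $v$ to its earlier end, which lies in $W(v)$.
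This contributes at most $\kappa$ to each out-degree.
Every other edge of the second kind joins a child $v$ of $x$ to a vertex of $O(x)$, and we direct it away from $v$.
By Lemma~\ref{lem:basic}~(iii), this contributes at most $t\kappa^3$.

Finally, take a guard edge joining $a$ to $u\in\Sigma[b]$.
If $u$ is a child of $b$, then direct the edge from $u$ to $a$.
Otherwise $u\in W(b)$, and we direct it from $a$ to $u$.
By Lemma~\ref{lem:triple}~(ii), each of these two cases contributes at most $2\kappa$.
Every out-degree is thus at most $t\kappa^3+5\kappa\le\beta$.
\end{proof}

For a heavy vertex $v\in B_{ab}$ and a vertex $u$, let $\rho(v,u)$ be the distance from $v$ to $u$ in $G-\{a,b\}$, with $\rho(v,a)=\rho(v,b)=\infty$.
We call $v$ {\it deep} if every vertex $u$ with $\rho(v,u)\le4$ is later than both $a$ and $b$.

\begin{lemma}\label{lem:deep}
The following hold:
\begin{enumerate}[(i)]
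\item In each heavy bundle, all but at most $\alpha$ vertices are deep.
\item For each vertex $y$, at most $\alpha$ deep vertices $v$ satisfy $\rho(v,y)\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that for a heavy bundle $B_{ab}$ and a vertex $z$,
\begin{equation}\label{eq:ball}
|\{v\in B_{ab}:\rho(v,z)\le4\}|\le4t .
\end{equation}
Otherwise, for some $i\in\{1,2,3,4\}$, there are $t$ vertices of $B_{ab}$ at distance exactly $i$ from $z$ in $G-\{a,b\}$.
Each of them is adjacent to $a$, to $b$, and to the ball of radius $i-1$ around $z$ in $G-\{a,b\}$.
Contracting this ball yields a $K_{3,t}$-minor, which is a contradiction.

(i) Let $a<b$, and suppose that $v\in B_{ab}$ is not deep.
Some path of length at most $4$ in $G-\{a,b\}$ starts at $v$ and contains a vertex earlier than $b$.
Let $z$ be the earliest vertex on this path.
Then $\rho(v,z)\le4$, and adding the edge $bv$ shows that $z\in W(b)$.
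By~\eqref{eq:ball}, there are at most $4t\kappa\le\alpha$ such vertices $v$.

(ii) Let $v\in B_{ab}$ be deep with $\rho(v,y)\le4$.
All vertices of a shortest path from $y$ to $v$ in $G-\{a,b\}$ are later than $a$ and $b$.
Extending the path by $va$ or by $vb$ shows that $a,b\in W(y)$.
There are thus at most $\kappa^2$ choices for the bundle, and~\eqref{eq:ball} leaves at most $4t\kappa^2=\alpha$ choices for $v$.
\end{proof}

\section{Graphs with no $K_{3,t}$-minor: Reducible Configurations}\label{sec:reducible}

Let $U\subseteq V(G)$.
A tight triple is {\it intact} if $U$ contains all three of its bundles.
An intact triple $T$ {\it locks} every heavy vertex of $U$ whose bundle has an end in $T$.
A vertex of $U$ is {\it unlocked} if no intact triple locks it.
A heavy vertex $v\in B_{ab}\cap U$ is {\it free} if every $u\in U$ with $\rho(v,u)\le3$ belongs to $\Sigma[a]\cup\Sigma[b]$.
Only these four notions depend on $U$; the objects of Section~\ref{sec:bundles} stay fixed.

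A {\it reducible configuration} in $U$ is one of the following:
\begin{enumerate}[(C1)]
\item A vertex of $U$ that is not heavy and whose degrees in $J[U]$ and $L[U]$ sum to at most $r/10$.
\item An unlocked heavy vertex of $U$ whose degree in $J[U]$ is at most $D$.
\item For an intact triple $T$, a set consisting of $n$ free vertices from each of the three bundles of $T$.
\end{enumerate}

\begin{lemma}\label{lem:color}
If every non-empty subset of $V(G)$ contains a reducible configuration, then $G^*$ has a proper $k$-coloring.
\end{lemma}

\begin{proof}
Starting from $U=V(G)$, delete reducible configurations one at a time until $U$ is empty.
We will color the configurations in the reverse order.
When a configuration is about to be colored, the colored vertices are therefore exactly the other vertices of the set $U$ from which it was deleted.

Let $T$ be a tight triple.
While $T$ is intact, a heavy vertex whose bundle has an end in $T$ is locked.
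By Lemma~\ref{lem:triple}~(ii), such a vertex can then be deleted only in a configuration (C3) for $T$.
Hence exactly one such configuration $X_T$ is deleted, and
\begin{equation}\label{eq:order}
\text{$X_T$ is colored after all other heavy vertices whose bundle has an end in $T$.}
\end{equation}
Call the vertices in the sets $X_T$ {\it delayed}.

Let $M'$ be obtained from $M$ by removing the edges that correspond to delayed vertices.
A tight triple spans at most $3r/2-3n$ edges of $M'$, so any three vertices span at most $7r/5$ edges of $M'$.
A set $S$ of at least four vertices spans at most $r|S|/2\le\frac{5r}{4}\lfloor|S|/2\rfloor$ edges.
By Theorem~\ref{thm:NK}, $M'$ has a proper edge-coloring with $\lceil 7r/5\rceil$ of our $k$ colors.
Call these colors {\it ordinary} and the others {\it spare}.
There are at least $r/10-1$ spare colors.

For a heavy bundle $B$, let $R(B)$ be the set of colors on the edges of $M'$ that correspond to vertices of $B$.
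Then $|R(B)|$ is the number of vertices of $B$ that are not delayed.
Moreover, $R(B)\cap R(B')=\emptyset$ whenever $B$ and $B'$ are distinct heavy bundles with a common end.
Let $R(x)$ be the union of the sets $R(B)$ over the heavy bundles $B$ that have $x$ as an end.

We build a partial coloring $\vp$ that satisfies the following at all times:
\begin{enumerate}[(P1)]
\item Colored vertices that are adjacent in $G^*$ have distinct colors.
\item For each tight triple $T$, if both ends of a guard edge of $T$ are colored and neither is in $X_T$, then they have distinct colors.
\item A colored vertex that is not heavy has an ordinary color. If its first parent is $x$, then this color is not in $R(x)$.
\item A colored vertex of a heavy bundle $B$ that is not delayed has a color in $R(B)$ or a spare color.
\end{enumerate}
A vertex of type (C1) or (C2) will receive a color that appears on none of its colored neighbors in $G^*\cup J$.
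This preserves (P1) and (P2).

\begin{claim}
The coloring extends to a configuration of type (C1).
\end{claim}

\begin{proof}
Let $v$ be the vertex.
It has at most $r/10$ colored neighbors in $J\cup L$.
Every other neighbor of $v$ in $G^*$ is a major child of the first parent $x$ of $v$, if $x$ exists.
Let $F$ consist of $R(x)$ together with the ordinary colors already used on major children of $x$, and let $F=\emptyset$ if $v$ has no parent.
By (P4), each color in $F\setminus R(x)$ is used on a major child of $x$ that is delayed or not heavy.
The remaining major children of $x$ number exactly $|R(x)|$, so $|F|\le r$.
Since $r+r/10<\lceil 7r/5\rceil$, some ordinary color is outside $F$ and appears on no neighbor of $v$ in $J\cup L$.
Use it on $v$.
\end{proof}

A vertex $v\in B$ of type (C2) is colored by the following rule.
If some color of $R(B)$ appears on no neighbor of $v$ in $G^*\cup J$, then $v$ receives such a color.
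Otherwise $v$ receives a spare color that appears on no such neighbor.

\begin{claim}
The rule above can always be carried out.
\end{claim}

\begin{proof}
For a heavy bundle $B$ and an end $x$ of $B$, let $\lambda(B,x)$ be the number of colors of $R(B)$ currently used on $\Lambda(x)$.
This number never decreases.
Let $s(B)$ be the number of vertices of $B$ that are not delayed and currently have a spare color.
We first show that for $B=B_{ab}$,
\begin{equation}\label{eq:spare}
s(B)\le\lambda(B,a)+\lambda(B,b)+D .
\end{equation}

We may assume $s(B)>0$.
Consider the moment when the most recent of these $s(B)$ vertices, say $w$, was colored.
Each color of $R(B)$ then appeared on a neighbor of $w$ in $G^*\cup J$.
At most $D$ colored vertices were neighbors of $w$ in $J$.
Every other neighbor of $w$ lies in $\Lambda(a)\cup\Lambda(b)$ or is a major child of $a$ or $b$.
By~\eqref{eq:order}, no delayed major child of $a$ or $b$ was colored yet.
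By (P3) and (P4), a colored major child of $a$ or $b$ outside $B$ did not have a color in $R(B)$.
Hence at least $|R(B)|-\lambda(B,a)-\lambda(B,b)-D$ colors of $R(B)$ were used on vertices of $B$ that are not delayed.
Since $B$ has exactly $|R(B)|$ vertices that are not delayed, \eqref{eq:spare} follows.

Next, fix a vertex $x$ and sum~\eqref{eq:spare} over the heavy bundles $B=B_{xy}$.
We bound the terms by Lemma~\ref{lem:basic}.
\begin{itemize}
\item The sets $R(B)$ are disjoint, so the terms $\lambda(B,x)$ sum to at most $|\Lambda(x)|\le\kappa\eta r$.
\item At most $\kappa$ of the bundles are owned by $x$, and their terms $\lambda(B,y)$ sum to at most $\kappa^2\eta r$.
\item If $B$ is owned by $y$, then $\lambda(B,y)\le|\Lambda(y)|\le\kappa\eta|B|$. These terms sum to at most $\kappa\eta r$.
\item The terms $D$ sum to at most $D\eta^{-\kappa-1}$.
\end{itemize}
Since $r$ is large, we obtain
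\begin{equation}\label{eq:sparesum}
\sum_{B}s(B)\le3\kappa^2\eta r+D\eta^{-\kappa-1}\le\frac{r}{50}.
\end{equation}

Now let $v\in B_{ab}$ be a vertex of type (C2) that is about to be colored.
By (P3), a spare color can appear only on a heavy vertex, and so not on $\Lambda(a)\cup\Lambda(b)$.
By~\eqref{eq:order} and~\eqref{eq:sparesum}, at most $2r/50$ major children of $a$ or $b$ have a spare color.
Thus at most $r/25+D<r/10-1$ spare colors appear on neighbors of $v$ in $G^*\cup J$, and a spare color is available if it is needed.
\end{proof}

\begin{claim}
The coloring extends to a configuration of type (C3).
\end{claim}

\begin{proof}
Let the configuration be $X=X_T$, where $T=\{a,b,c\}$.
For $x\in T$, let $C_x$ be the set of colors currently used on $\Sigma[x]$.
For distinct $x,y\in T$, let $A_{xy}$ be the set of colors, ordinary or spare, that are not in $C_x\cup C_y$.
We will give the $3n$ vertices of $X$ distinct colors, with each vertex of $X\cap B_{xy}$ colored from $A_{xy}$.

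We first check that this preserves (P1) and (P2).
By symmetry, consider $v\in X\cap B_{ab}$ and a colored vertex $u\notin\Sigma[a]\cup\Sigma[b]$.
Since $v$ is free, $\rho(v,u)>3$.
If $uv$ were an edge of $G^*$, then $uv\in E(G)$, or $u,v\in\Sigma(z)$ for some $z\notin\{a,b\}$.
Either case gives $\rho(v,u)\le2$.
Suppose instead that $uv$ is a guard edge of a tight triple $T'\ne T$.
Then $\{u,v\}=\{a',u'\}$ with $u'\in\Sigma[b']$ for some distinct $a',b'\in T'$.
Choose $w\in B_{a'b'}\setminus\{a,b\}$.
Since $T'\cap T=\emptyset$, the walk from $a'$ through $w$ and $b'$ to $u'$ avoids $a$ and $b$, so $\rho(v,u)\le3$.
Both cases are impossible, so (P1) and (P2) are preserved.
Conditions (P3) and (P4) do not concern $X$.

It remains to verify Hall's condition.
The set $\Sigma[a]\cup\Sigma[b]$ has at most $2r+2-|B_{ab}|\le 8r/5+2$ vertices, and it contains the uncolored set $X$.
Therefore
\[
|A_{ab}|\ge k-\left(\frac{8r}{5}+2-3n\right)\ge3n-\frac{r}{10}-2\ge2n,
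\]
and the same holds for $A_{bc}$ and $A_{ca}$.
This settles the subsets of $X$ that meet at most two bundles.
For the other subsets, it suffices to show that $|A_{ab}\cup A_{bc}\cup A_{ca}|\ge3n$.

Let $q$ be the number of colors outside this union.
Each of these colors lies in at least two of $C_a,C_b,C_c$.
For $x\in T$, the set $\Sigma(x)$ contains the $2n$ uncolored vertices of $X$ from the two bundles of $T$ with end $x$.
Hence $|C_x|\le r+1-2n$, and
\begin{equation}\label{eq:dead}
2q\le|C_a|+|C_b|+|C_c|\le3r+3-6n .
\end{equation}
We show that one of the two inequalities is strict.
If some hub $x$ is uncolored, then $|C_x|\le r-2n$, and the second inequality is strict.
So assume that all three hubs are colored.
The graph $G[T]$ has three vertices, so one of them, say $a$, has even degree in $G[T]$.
If $a$ is adjacent to both $b$ and $c$, then $\vp(a)$ lies in all three sets by Lemma~\ref{lem:triple}~(iii).
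If $a$ is adjacent to neither, then guard edges of $T$ join $a$ to all of $\Sigma[b]\cup\Sigma[c]$, so $\vp(a)$ lies only in $C_a$ by (P2).
In both cases the first inequality in~\eqref{eq:dead} is strict.

Thus $q\le\lfloor(3r+2)/2\rfloor-3n=k-3n$, as required.
\end{proof}

By the three claims, every configuration can be colored in its turn.
By (P1), the result is a proper $k$-coloring of $G^*$.
\end{proof}

\section{Graphs with no $K_{3,t}$-minor: Discharging Rules}\label{sec:discharging}

By Lemma~\ref{lem:color}, Theorem~\ref{thm:main} follows once we show that every non-empty subset of $V(G)$ contains a reducible configuration.
Suppose that a non-empty set $U$ contains none.

Charge is held by the vertices of $U$ and by the intact triples.
Each intact triple starts with charge $0$.
Each $v\in U$ starts with charge
\[
\mu(v)=\frac{d_J(v)}{D}+\frac{10\,(d_J(v)+d_L(v))}{r},
\]
where $d_J(v)$ and $d_L(v)$ are the degrees of $v$ in $J[U]$ and $L[U]$.
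By Lemma~\ref{lem:sparse} and the choice of $D$ and $\eta$, the total charge is at most
\begin{equation}\label{eq:total}
\left(\frac{2\beta}{D}+\frac{20\beta}{r}+40\kappa\eta\right)|U|
=\left(\frac{6}{1000\alpha}+\frac{20\beta}{r}\right)|U|<\frac{|U|}{100\alpha}.
\end{equation}

A vertex $y$ of $G$ {\it touches} a deep vertex $v$ if $\rho(v,y)\le4$.
We move charge by three rules, in which $T$ and $T'$ are intact triples and may be equal:
\begin{enumerate}[(R1)]
\item An unlocked vertex $y\in U$ gives $\frac{1}{2\alpha}$ to $T$ for each deep vertex in a bundle of $T$ that $y$ touches.
\item For each hub $y$ of $T'$, the triple $T'$ gives $\frac{1}{2\alpha}$ to $T$ for each deep vertex in a bundle of $T$ that $y$ touches.
\item The triple $T$ gives $\frac{1}{100\alpha}$ to each vertex that it locks.
\end{enumerate}
Let $\mu^*$ denote the resulting charge.

\begin{claim}
Each vertex $v\in U$ satisfies $\mu^*(v)\ge\frac{1}{100\alpha}$.
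\end{claim}

\begin{proof}
A locked vertex gives nothing and receives at least $\frac{1}{100\alpha}$ by (R3).
Suppose that $v$ is unlocked.
If $v$ is not heavy, then $d_J(v)+d_L(v)>r/10$, since $v$ is not of type (C1).
If $v$ is heavy, then $d_J(v)>D$, since $v$ is not of type (C2).
In both cases $\mu(v)>1$.
By Lemma~\ref{lem:deep}~(ii), $v$ gives at most $\frac12$ by (R1), so $\mu^*(v)>\frac12$.
\end{proof}

\begin{claim}
Each intact triple $T$ satisfies $\mu^*(T)\ge0$.
\end{claim}

\begin{proof}
Since $U$ has no configuration of type (C3), some bundle $B_{ab}$ of $T$ has at most $n-1<r/5$ free vertices.
By Lemma~\ref{lem:triple}~(i) and Lemma~\ref{lem:deep}~(i), at least $r/5-\alpha$ vertices of $B_{ab}$ are deep and not free.

Let $v$ be such a vertex.
There is a vertex $u\in U\setminus(\Sigma[a]\cup\Sigma[b])$ with $\rho(v,u)\le3$.
If $u$ is unlocked, then $u$ gives $\frac{1}{2\alpha}$ to $T$ on account of $v$ by (R1).
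Otherwise $u\in\Sigma(y)$ for a hub $y$ of some intact triple $T'$.
We have $y\notin\{a,b\}$ by the choice of $u$, so $\rho(v,y)\le4$.
Then $T'$ gives $\frac{1}{2\alpha}$ to $T$ on account of $v$ by (R2).

On the other hand, $T$ gives at most $\frac32$ by (R2), because of Lemma~\ref{lem:deep}~(ii), and it locks at most $3r$ vertices.
Since $r$ is large,
\[
\mu^*(T)\ge\frac{r/5-\alpha}{2\alpha}-\frac32-\frac{3r}{100\alpha}=\frac{7r}{100\alpha}-2\ge0 .\qedhere
\]
\end{proof}

The rules preserve the total charge, and by the two claims this total is at least $\frac{|U|}{100\alpha}$.
This contradicts~\eqref{eq:total}, and the proof of Theorem~\ref{thm:main} is complete.

\section{Concluding remarks}

Applying Theorem~\ref{thm:main} with $r=\max\{\Delta,r_0\}$ shows that $\chi(G^2)\le3\Delta/2+C$ for every planar graph $G$, where $C$ is an absolute constant.
The value of $r_0$ given by our proof is enormous, mainly because of the term $D\eta^{-\kappa-1}$ in~\eqref{eq:sparesum}, and we have not tried to reduce it.
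We do not settle Conjectures~\ref{conj:wegner} and~\ref{conj:song} for the finitely many values of $\Delta$ and $r$ below $r_0$.

Theorem~\ref{thm:HHMR} holds for list coloring, whereas our argument does not.
We use in an essential way that the vertices of a bundle share the colors in $R(B)$, and that the spare colors are the same throughout the graph.
It is natural to ask whether lists of size $\lfloor 3\Delta/2\rfloor+1$ suffice for the square of a planar graph with large maximum degree $\Delta$.

\end{document}
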